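\documentclass[letterpaper,11pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[top=1in, bottom=1in, left=1in, right=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\Sn}{\mathbb{S}^n}
\newcommand{\gs}{g_{\mathbb{S}}}

\begin{document}
\title{Alexandrov--Fenchel inequalities for fractional GJMS operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, on the conformal infinity of hyperbolic space, the total fractional $Q$-curvature is monotone in the order, metric by metric. For $n\geq3$ and $0<\delta<\gamma<\frac n2$, the normalized total $Q_{2\delta}$-curvature raised to the power $\frac1{n-2\delta}$ is at most the corresponding quantity of order $2\gamma$, with equality only for round metrics. This holds for every conformal metric on $\Sn$ if $\delta\leq1$, and for those with $Q_{2\delta}\geq0$ if $\delta\leq\frac n2-1$. All pairs of subcritical GJMS operators of integer order are included, and in high orders the sign condition cannot be dropped. We obtain a two-parameter family of sharp Sobolev inequalities which refines those of Lieb and Beckner. The proofs rest on a sharp H\"older inequality for Riesz energies.
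\end{abstract}

\maketitle

\section{Introduction}

Let $(X^{n+1},g_+)$, $n\geq3$, be a Poincar\'e-Einstein manifold with conformal infinity $(M,[\hat g])$. Thus $Ric_{g_+}=-ng_+$, and each representative $\hat g$ determines a defining function $r$ for which $g_+=r^{-2}(dr^2+g_r)$ near $M$ and $g_0=\hat g$. Take $\gamma\in(0,\frac n2)\setminus\mathbb N$ with $\frac{n^2}4-\gamma^2$ outside the spectrum of $-\Delta_+$. Each $f\in C^\infty(M)$ is then the boundary datum of exactly one solution of
\[
\Delta_+U+\Big(\frac{n^2}4-\gamma^2\Big)U=0,\qquad U=r^{\frac n2-\gamma}U_1+r^{\frac n2+\gamma}U_2,\qquad U_1|_M=f .
\]
The fractional GJMS operator and the fractional $Q$-curvature are
\[
P^{\hat g}_{2\gamma}f=2^{2\gamma}\frac{\Gamma(\gamma)}{\Gamma(-\gamma)}\,U_2|_M,\qquad Q^{\hat g}_{2\gamma}=\frac2{n-2\gamma}P^{\hat g}_{2\gamma}(1);
\]
see \cite{GZ,CC}. At integer values of $\gamma$ the family continues to the differential operators of \cite{GJMS}. In particular $Q_2$ is a multiple of the scalar curvature, and $Q_4$ is the curvature attached to the Paneitz operator.

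The model is $\mathbb H^{n+1}$, whose conformal infinity is the round sphere $(\Sn,[\gs])$. We measure total curvatures against it by setting
\[
E_\gamma(\hat g)=\frac{\int_MQ^{\hat g}_{2\gamma}\,dv_{\hat g}}{\int_{\Sn}Q^{\gs}_{2\gamma}\,dv_{\gs}},\qquad
E_0(\hat g)=\frac{\mathrm{Vol}(M,\hat g)}{|\Sn|},\qquad
y_\gamma=\inf_{h\in[\hat g]}\frac{E_\gamma(h)}{E_0(h)^{\frac{n-2\gamma}n}} .
\]
So $y_\gamma=Y_{2\gamma}(M,[\hat g])/Y_{2\gamma}(\Sn,[\gs])$ is the normalized fractional Yamabe constant. How these quantities depend on $\gamma$ is a basic question about the family $P_{2\gamma}$. The constants $y_{1/2}$ and $y_1$ were compared in \cite{CLW,WZ,WW}. Zhou obtained comparisons over whole intervals of orders, among them the following.

\begin{theorem}[\cite{Zh}]\label{thmZ}
Let the conformal infinity of $(X^{n+1},g_+)$ have nonnegative Yamabe constant, and let $1<\gamma<\min\{2,\frac n2\}$. Then $y_\gamma\leq y_1^\gamma$, with equality only for $\mathbb H^{n+1}$.
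\end{theorem}

Results of this kind compare two infima. In this paper we compare the total curvatures themselves, for one and the same metric. For $g\in[\gs]$ put
\[
W_\gamma(g)=E_\gamma(g)^{\frac1{n-2\gamma}},\qquad 0\leq\gamma<\tfrac n2 .
\]
This is the radius of the round sphere having the same total $Q_{2\gamma}$-curvature as $g$. We call $g$ \emph{round} if it has constant sectional curvature. The sharp Sobolev inequality of Lieb and Beckner \cite{Li,Be} says that $W_0\leq W_\gamma$. It plays the role of the isoperimetric inequality, and the inequalities $W_\delta\leq W_\gamma$ for $0<\delta<\gamma$ would play the role of the Alexandrov--Fenchel inequalities between quermassintegrals.

For the $\sigma_k$-curvatures, which are of second order, such a chain is due to Guan and Wang \cite{GW}. For $Q$-curvatures, the closest earlier work is by Frank, Ge, Wang and Wei \cite{FGWW}, who recently found the sharp inequality for the pair $(\delta,\gamma)=(1,2)$ when $n\geq5$. We know of no earlier sharp result for another pair with $\delta>0$. Our main theorem is as follows.

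\begin{theorem}\label{thmA}
Let $n\geq3$, $0<\delta<\gamma<\frac n2$ and $\delta\leq\max\{1,\frac n2-1\}$. Let $g\in[\gs]$, and if $\delta>1$ assume that $Q^g_{2\delta}\geq0$. Then
\begin{equation}\label{AF}
W_\delta(g)\leq W_\gamma(g),
\end{equation}
and equality holds exactly when $g$ is round.
\end{theorem}

In particular, for every conformal metric which is not round, $\gamma\mapsto W_\gamma(g)$ is strictly increasing on $[0,1]$. The theorem also covers every pair of integers $0<\delta<\gamma<\frac n2$. The condition $Q_{2\delta}\geq0$ takes the place of convexity. Without it, \eqref{AF} fails, even up to a constant factor, whenever $\delta>\frac52$ and $\gamma$ is close to $\delta$ (Proposition \ref{fail}).

For $\delta\leq1$ the inequality holds on the whole Sobolev space. Write $A_\gamma=|\Sn|\,\Gamma(\frac n2+\gamma)/\Gamma(\frac n2-\gamma)$.

\begin{theorem}\label{thmB}
Let $n\geq3$, $0<\delta\leq1$ and $\delta<\gamma<\frac n2$. Every real $f\in\dot H^\gamma(\mathbb R^n)$ satisfies
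\begin{equation}\label{sob}
\left(\frac1{A_\delta}\int_{\mathbb R^n}\Big|(-\Delta)^{\frac\delta2}|f|^{\frac{n-2\delta}{n-2\gamma}}\Big|^2dx\right)^{\frac1{n-2\delta}}
\leq\left(\frac1{A_\gamma}\int_{\mathbb R^n}\big|(-\Delta)^{\frac\gamma2}f\big|^2dx\right)^{\frac1{n-2\gamma}} .
\end{equation}
Equality holds exactly for $f=c\,(b^2+|x-x_0|^2)^{-\frac{n-2\gamma}2}$ with $c\in\mathbb R$, $b>0$, $x_0\in\mathbb R^n$.
\end{theorem}

The sharp Sobolev inequality is the limit $\delta\to0$. In Section \ref{app} we deduce a refinement of the Beckner--Onofri inequality and a sharp bound for total mean curvature. We also use Theorem \ref{thmZ} to show that $W_1\leq W_\gamma$ characterizes $\mathbb H^{n+1}$ among Poincar\'e-Einstein manifolds of positive Yamabe type, so the restriction to the sphere is necessary. Two cases remain open: the orders $\max\{1,\frac n2-1\}<\delta<\frac n2$, and whether the sign condition is needed for $1<\delta\leq\frac52$.

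Both theorems come from an inequality for measures. Let $\sigma$ be the uniform probability measure on $\Sn\subset\mathbb R^{n+1}$. For $a<\frac n2$ define
\[
k_a(x,y)=c_a(1-x\cdot y)^{-a},\qquad I_a(\nu)=\iint k_a(x,y)\,d\nu(x)\,d\nu(y),
\]
where $c_a>0$ is chosen so that $I_a(\sigma)=1$.

\begin{theorem}\label{thmC}
Let $n\geq3$, $0<\alpha<\beta<\frac n2$ and $\beta\geq\min\{1,\frac n2-1\}$. If $\nu$ is a positive measure with $I_\beta(\nu)<\infty$ and $0\leq w\in L^{\beta/(\beta-\alpha)}(\nu)$, then
\begin{equation}\label{hold}
I_\alpha(w\nu)\leq I_\beta(\nu)^{\alpha/\beta}\,\|w\|^2_{L^{\beta/(\beta-\alpha)}(\nu)} .
\end{equation}
For $w\nu\neq0$, equality holds exactly when $\nu=c\rho^{n-\beta}\sigma$ and $w=c'\rho^{\beta-\alpha}$, where $c,c'>0$ and $\rho^2\gs$ is the pullback of $\gs$ by a conformal diffeomorphism.
\end{theorem}

H\"older's inequality gives \eqref{hold} with a larger constant. To reach the constant $1$, we test the second variation at a maximizer with the coordinate functions. This idea goes back to Hersch \cite{He}, and Frank and Lieb \cite{FL} used it for the Hardy--Littlewood--Sobolev inequality. Following Hang and Yang \cite{HY}, we first lower an exponent, which gives compactness and centers the maximizer. In \cite{FL} the test produces a single term with a sign. Here it produces two competing terms, one for each order, and the new step is to compare them. We do this by applying the heat semigroup to a pointwise inequality between the potential of one order and a power of the potential of the other, a relation reminiscent of the barriers in \cite{Zh}. To remove the sign condition for $\delta\leq1$ we use Moreau's decomposition \cite{Mo}, which was applied to higher order Sobolev inequalities in \cite{GG}.

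Section \ref{model} collects formulas on the sphere. Theorem \ref{thmC} is proved in Section \ref{riesz}, and Theorems \ref{thmA} and \ref{thmB} in Section \ref{curv}. Section \ref{app} contains the applications.

\section{Round Sphere $\Sn$}\label{model}

Let $\Delta=\Delta_{\gs}$, and let $\lambda_l=l(l+n-1)$ be the eigenvalues of $-\Delta$. For a function or measure $\eta$, let $\eta_l$ be its component of degree $l$ in spherical harmonics, and $\|\eta_l\|$ the norm of this component in $L^2(\sigma)$. A function $\eta$ is identified with the measure $\eta\sigma$.

Put $K_a\eta(x)=\int k_a(x,y)\,d\eta(y)$. By the Funk--Hecke formula (see \cite{Be,FL}), $K_a$ acts on harmonics of degree $l$ by $e_l(a)$, where
\begin{equation}\label{FH}
e_l(a)=\frac{(a)_l}{(n-a)_l},\qquad c_a=2^a\,\frac{\Gamma(\frac n2)\Gamma(n-a)}{\Gamma(n)\Gamma(\frac n2-a)},
\end{equation}
and $(a)_l=a(a+1)\cdots(a+l-1)$. For $-1<a<\frac n2$ and every finite positive measure $\eta$,
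\begin{equation}\label{exp}
I_a(\eta)=\sum_{l\geq0}e_l(a)\|\eta_l\|^2 ,
\end{equation}
as one sees by replacing $x\cdot y$ with $s\,x\cdot y$ and letting $s\uparrow1$. Hence $I_a(\eta)\geq\eta(\Sn)^2$ for $a>0$, while $I_a(\eta)\leq\eta(\Sn)^2$ for $-1<a<0$.

From now on let $0<a<\frac n2$, and put
\[
L_a=K_a^{-1},\qquad \|f\|_a^2=\int fL_af\,d\sigma .
\]
This is a Hilbert norm on $H^{\frac n2-a}(\Sn)$. If $a=\frac n2-\gamma$, the eigenvalues of $P^{\gs}_{2\gamma}$ are $\Gamma(l+n-a)/\Gamma(l+a)$ by \cite{Be}, so $P_{2\gamma}^{\gs}$ is a positive multiple of $L_a$. By conformal covariance, $g=u^2\gs$ satisfies
\begin{equation}\label{dict}
Q^g_{2\gamma}=Q^{\gs}_{2\gamma}\,u^{a-n}L_a(u^a),\qquad E_\gamma(g)=\|u^a\|_a^2 .
\end{equation}

Let $\Phi$ be a conformal diffeomorphism with $\Phi^*\gs=\rho^2\gs$. Then $1-\Phi x\cdot\Phi y=\rho(x)\rho(y)(1-x\cdot y)$, and therefore
\begin{equation}\label{cov}
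I_a\big(\Phi_*(\rho^a\eta)\big)=I_a(\eta),\qquad K_a(\rho^{n-a})=\rho^a .
\end{equation}

For a positive measure $\eta$ with $0<I_a(\eta)<\infty$, define
\[
\omega_l(a,\eta)=\frac{e_l(a)\|\eta_l\|^2}{I_a(\eta)},\qquad
D_a(\eta)=1-\frac{I_{a-1}(\eta)}{I_a(\eta)},
\]
\[
z_a(\eta)=\frac{n-2a}aD_a(\eta),\qquad
p_a(\eta)=\sum_{i=1}^{n+1}\frac{I_a(x_i\eta)}{I_a(\eta)} .
\]
The numbers $\omega_l(a,\eta)$ are nonnegative and sum to $1$.

\begin{lemma}\label{Dlem}
With $h_a=(a-1)(n-a)$, we have
\begin{equation}\label{Dform}
D_a(\eta)=\sum_{l\geq1}\frac{\lambda_l}{\lambda_l+h_a}\,\omega_l(a,\eta)\geq c\,\big(1-\omega_0(a,\eta)\big)
\end{equation}
for some $c=c(n,a)>0$. In particular $z_a(\eta)\geq0$, with equality only if $\eta$ is a multiple of $\sigma$. Moreover $p_a>0$ and
\begin{equation}\label{pform}
a\Big(1+\frac1{p_a}\Big)=n-(n-a)\frac{z_a}{1+z_a} .
\end{equation}
\end{lemma}

\begin{proof}
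For $l\geq1$ we have $\lambda_l+h_a=(l+a-1)(l+n-a)>0$, and \eqref{FH} gives
\begin{equation}\label{ratio}
\frac{e_l(a-1)}{e_l(a)}=\frac{h_a}{\lambda_l+h_a} .
\end{equation}
Together with \eqref{exp}, this proves \eqref{Dform}. By \eqref{FH} again, $(1-x\cdot y)k_a=\frac{n-2a}{n-a}k_{a-1}$. Hence
\[
p_a=1-\frac{n-2a}{n-a}(1-D_a)=\frac{a(1+z_a)}{n-a},
\]
which is \eqref{pform}.
\end{proof}

\section{$I_\alpha$ vs. $I_\beta$}\label{riesz}

Fix $\alpha,\beta$ as in Theorem \ref{thmC}, and put $\theta=\beta/\alpha$. For $1<\tau\leq\theta$ let $q=\frac\tau{\tau-1}$, and define
\[
\mathcal J_\tau(\nu,w)=\frac{I_\alpha(w\nu)^\tau}{I_\beta(\nu)\big(\int w^qd\nu\big)^{2\tau-2}},\qquad \Lambda_\tau=\sup\mathcal J_\tau .
\]
The supremum is over positive measures $\nu$ with $0<I_\beta(\nu)<\infty$ and nonzero $w\geq0$ in $L^q(\nu)$. Inequality \eqref{hold} says that $\Lambda_\theta=1$. Throughout this section we write
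\[
\xi=w\nu,\qquad \mu=w^q\nu .
\]
Multiplying $\nu$ or $w$ by a positive constant does not change $\mathcal J_\tau$. We call a pair \emph{normalized} if $I_\beta(\nu)=\mu(\Sn)=1$, and \emph{centered} if $\int x\,d\mu=0$.

\begin{lemma}\label{exist}
We have $1\leq\Lambda_\tau<\infty$. If $\tau<\theta$, the supremum is attained.
\end{lemma}

\begin{proof}
The pair $(\sigma,1)$ gives $\Lambda_\tau\geq1$. The kernel $k_\alpha$ is bounded below by a positive constant, and $k_\alpha^\theta$ is a multiple of $k_\beta$. For a normalized pair, H\"older's inequality with respect to $\nu\otimes\nu$ therefore gives
\begin{equation}\label{tail}
I_\alpha(\xi)^\tau\leq\iint k_\alpha^\tau\,d\nu\,d\nu\leq C,\qquad
\Big(\iint_{\{k_\alpha>N\}}k_\alpha\,d\xi\,d\xi\Big)^\tau\leq CN^{\tau-\theta} .
\end{equation}

Let $\tau<\theta$, and take a normalized maximizing sequence. The measures $\nu_j$ and $\xi_j$ have mass at most $1$, so along a subsequence they converge weakly to some $\nu$ and $\xi$. Lower semicontinuity gives $I_\beta(\nu)\leq1$. For continuous $\phi$, the bound $|\int\phi\,d\xi_j|\leq\|\phi\|_{L^\tau(\nu_j)}$ passes to the limit. Hence $\xi=w\nu$ with $\int w^qd\nu\leq1$. Finally $\min\{k_\alpha,N\}$ is continuous, so the second bound in \eqref{tail} shows that $I_\alpha(\xi)^\tau\geq\Lambda_\tau$. Thus $(\nu,w)$ is a maximizer.
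\end{proof}

A conformal diffeomorphism acts on pairs by
\begin{equation}\label{act}
\tilde\nu=\Phi_*(\rho^\beta\nu),\qquad \tilde w\circ\Phi=\rho^{\alpha-\beta}w .
\end{equation}
Then $\tilde\xi=\Phi_*(\rho^\alpha\xi)$, so both energies are unchanged by \eqref{cov}. Also $\tilde\mu=\Phi_*(\rho^\kappa\mu)$, where $\kappa=\beta-q(\beta-\alpha)$ vanishes exactly when $\tau=\theta$. In particular $\mathcal J_\theta$ is invariant.

\begin{lemma}\label{center}
If $\tau<\theta$, every maximizer is centered. If $\tau=\theta$, every maximizer can be centered by \eqref{act}.
\end{lemma}

\begin{proof}
Let $\tau<\theta$, and use the dilations with $\rho_t=(\cosh t-x_i\sinh t)^{-1}$. By maximality, $\int\rho_t^\kappa d\mu$ has a minimum at $t=0$. Its derivative there is $\kappa\int x_i\,d\mu$, and $\kappa\neq0$.

If $\tau=\theta$, then $\tilde\mu=\Phi_*\mu$. Since $I_\beta(\nu)<\infty$, the measure $\mu$ has no atoms. Hersch's lemma \cite{He} then provides $\Phi$ such that $\Phi_*\mu$ has center of mass zero.
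\end{proof}

In the next three statements, $(\nu,w)$ is a normalized centered maximizer for some $\tau\in(1,\theta]$. We abbreviate $z_\alpha=z_\alpha(\xi)$ and $z_\beta=z_\beta(\nu)$, and likewise for $D$ and $p$. Introduce the positive potentials
\[
F=\frac{K_\alpha\xi}{I_\alpha(\xi)},\qquad G=K_\beta\nu ,
\]
both of which lie in $L^1(\sigma)$.

\begin{lemma}\label{EL}
We have $F\xi=\mu=G\nu$. Moreover $G=F^\tau$ holds $\mu$-a.e., and $G\geq F^\tau$ holds $\sigma$-a.e.
\end{lemma}

\begin{proof}
For bounded Borel functions $\phi,\psi$ and small $\epsilon$, replace $\xi$ by $(1+\epsilon\phi)\xi$ and $\nu$ by $(1+\epsilon\psi)\nu$. The mass of $\mu$ becomes
\begin{multline}\label{mass}
\int(1+\epsilon\phi)^q(1+\epsilon\psi)^{1-q}d\mu\\
=1+\epsilon\int\big(q\phi+(1-q)\psi\big)d\mu+\epsilon^2\frac{q(q-1)}2\int(\phi-\psi)^2d\mu+O(\epsilon^3).
\end{multline}
The first variation of $\log\mathcal J_\tau$ vanishes, that is,
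\[
2\tau\Big(\int\phi F\,d\xi-\int\phi\,d\mu\Big)-2\Big(\int\psi G\,d\nu-\int\psi\,d\mu\Big)=0 .
\]
So $F\xi=\mu=G\nu$. It follows that $w^q=G>0$ and $F=w^{q-1}$ hold $\nu$-a.e. Since $(q-1)\tau=q$, we get $G=F^\tau$ there.

Now fix $s>0$ and a bounded function $\eta\geq0$. For $\epsilon>0$, replace $\xi$ by $\xi+\epsilon s\eta\sigma$ and $\nu$ by $\nu+\epsilon\eta\sigma$. The function $(t_1,t_2)\mapsto t_1^qt_2^{1-q}$ is convex and homogeneous of degree one, hence subadditive. The new mass of $\mu$ is therefore at most $1+\epsilon s^q\int\eta\,d\sigma$, and maximality gives
\[
\int\big(\tau sF-G-(\tau-1)s^q\big)\eta\,d\sigma\leq0 .
\]
Thus, $\sigma$-a.e., $G\geq\tau sF-(\tau-1)s^q$ for all rational $s>0$. The supremum of the right side over $s$ is $F^\tau$.
\end{proof}

\begin{lemma}\label{second}
We have
\[
(n-\alpha)\frac{z_\alpha}{1+z_\alpha}\leq(n-\beta)\frac{z_\beta}{1+z_\beta}+n\Big(1-\frac\tau\theta\Big).
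\]
\end{lemma}

\begin{proof}
Use the first perturbation of the previous proof, with $\int\phi\,d\mu=\int\psi\,d\mu=0$. By Lemma \ref{EL}, none of the three factors of $\mathcal J_\tau$ changes to first order. Since $(\tau-1)(q-1)=1$, the second variation and \eqref{mass} give
\[
\tau\frac{I_\alpha(\phi\xi)}{I_\alpha(\xi)}\leq I_\beta(\psi\nu)+q\int(\phi-\psi)^2d\mu .
\]
The pair is centered, so we may take $\phi=x_i$ and $\psi=sx_i$. Summing over $i$ yields $\tau p_\alpha\leq s^2p_\beta+q(1-s)^2$. For $s=q/(p_\beta+q)$ this becomes $\tau p_\alpha\leq p_\beta q/(p_\beta+q)$, or equivalently
\[
1+\frac1{p_\alpha}\geq\tau\Big(1+\frac1{p_\beta}\Big).
\]
Multiply by $\alpha$ and apply \eqref{pform} to obtain
\[
n-(n-\alpha)\frac{z_\alpha}{1+z_\alpha}\geq\frac\tau\theta\Big(n-(n-\beta)\frac{z_\beta}{1+z_\beta}\Big).
\]
The lemma follows because $\tau\leq\theta$ and $z_\beta\geq0$.
\end{proof}

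The Euler--Lagrange relations give a comparison in the opposite direction.

\begin{proposition}\label{key}
We have $z_\beta\leq z_\alpha$.
\end{proposition}

\begin{proof}
\emph{Case 1: $\beta\geq1$.} The heat operator $e^{t\Delta}$ has a smooth positive kernel of mass one. By Lemma \ref{EL} and Jensen's inequality, $e^{t\Delta}G\geq(e^{t\Delta}F)^\tau$ at every point. Using Lemma \ref{EL} again, and Jensen's inequality for the probability measure $\mu$, we find
\[
\int e^{t\Delta}G\,d\nu=\int\frac{e^{t\Delta}G}G\,d\mu
\geq\int\Big(\frac{e^{t\Delta}F}F\Big)^\tau d\mu
\geq\Big(\int e^{t\Delta}F\,d\xi\Big)^\tau .
\]
In spherical harmonics this reads
\[
\sum_le^{-t\lambda_l}\omega_l(\beta,\nu)\geq\Big(\sum_le^{-t\lambda_l}\omega_l(\alpha,\xi)\Big)^\tau .
\]
Since $1-s^\tau\leq\tau(1-s)$ for $s\geq0$, we obtain for all $t>0$
\[
\sum_{l\geq1}(1-e^{-t\lambda_l})\,\omega_l(\beta,\nu)\leq\tau\sum_{l\geq1}(1-e^{-t\lambda_l})\,\omega_l(\alpha,\xi).
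\]
If $\beta>1$, then $h_\beta>0$, and we integrate against $h_\beta e^{-h_\beta t}dt$ over $(0,\infty)$. If $\beta=1$, then $h_\beta=0$, and we let $t\to\infty$. In both cases \eqref{Dform} gives
\[
D_\beta\leq\tau\sum_{l\geq1}\frac{\lambda_l}{\lambda_l+h_\beta}\,\omega_l(\alpha,\xi)\leq\tau D_\alpha .
\]
The last step uses that $h_a$ is increasing for $a<\frac n2$. As $\tau\leq\beta/\alpha$, we conclude that $z_\beta\leq\frac{n-2\beta}\alpha D_\alpha\leq z_\alpha$.

\emph{Case 2: $\beta<1$.} By hypothesis $n=3$ and $\beta\geq\frac12$. Young's inequality $w(x)w(y)\leq\frac1\tau+\frac1qw(x)^qw(y)^q$ gives
\[
I_{\alpha-1}(\xi)\leq\frac1\tau I_{\alpha-1}(\nu)+\frac1qI_{\alpha-1}(\mu)\leq\frac1\tau I_{\alpha-1}(\nu)+\frac1q,
\]
where we used $-1<\alpha-1<0$. Also $I_\alpha(\xi)=\Lambda_\tau^{1/\tau}\geq1$. Hence $\tau D_\alpha\geq1-I_{\alpha-1}(\nu)$. For $0<a<1$ and $l\geq1$ put
\[
m_l(a)=-e_l(a-1)=(1-a)\frac{(a)_{l-1}}{(4-a)_l}>0 .
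\]
Since $I_\beta(\nu)=1$, formula \eqref{exp} shows that
\begin{equation}\label{three}
\tau D_\alpha\geq\sum_{l\geq1}\big(e_l(\beta)+m_l(\alpha)\big)\|\nu_l\|^2,\qquad
D_\beta=\sum_{l\geq1}\big(e_l(\beta)+m_l(\beta)\big)\|\nu_l\|^2 .
\end{equation}
We compare the coefficients. Because $\beta\geq\frac12$ and $\alpha<1$,
\[
\frac{m_l(\alpha)}{m_l(\beta)}\geq\prod_{j=0}^{l-2}\Big(1-\frac{\beta-\alpha}{\beta+j}\Big)\prod_{j=0}^{l-1}\Big(1-\frac{\beta-\alpha}{4-\alpha+j}\Big)
\geq1-(\beta-\alpha)\Big(\frac{7l}3-2\Big).
\]
Here $\frac{7l}3-2\leq\frac8{15}\lambda_l$, since $\lambda_l=l(l+2)$ and $8l^2-19l+30>0$. Moreover $|h_\beta|\leq\frac54$, so \eqref{ratio} gives
\[
e_l(\beta)+m_l(\beta)=\frac{\lambda_l}{|h_\beta|}m_l(\beta)\geq\frac45\lambda_lm_l(\beta).
\]
Combining these bounds,
\[
m_l(\beta)-m_l(\alpha)\leq\tfrac23(\beta-\alpha)\big(e_l(\beta)+m_l(\beta)\big).
\]
Now \eqref{three} yields $\tau D_\alpha\geq\big(1-\frac23(\beta-\alpha)\big)D_\beta\geq\frac{3-2\beta}{3-2\alpha}D_\beta$. As $\tau\leq\beta/\alpha$, this implies $z_\beta\leq z_\alpha$.
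\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
By Lemma \ref{second} and Proposition \ref{key}, every normalized centered maximizer satisfies
\begin{equation}\label{small}
(\beta-\alpha)\frac{z_\alpha}{1+z_\alpha}\leq n\Big(1-\frac\tau\theta\Big).
\end{equation}
For each $\tau<\theta$ such a maximizer exists, by Lemmas \ref{exist} and \ref{center}. As $\tau\uparrow\theta$, \eqref{small} and \eqref{Dform} show that $\omega_0(\alpha,\xi)\to1$. H\"older's inequality gives $\xi(\Sn)\leq\nu(\Sn)^{1/\tau}\leq1$, and hence
\[
\omega_0(\alpha,\xi)\Lambda_\tau^{1/\tau}=\omega_0(\alpha,\xi)I_\alpha(\xi)=\xi(\Sn)^2\leq1 .
\]
Therefore
\begin{equation}\label{limit}
\lim_{\tau\uparrow\theta}\Lambda_\tau=1 .
\end{equation}
For a fixed pair with $w$ bounded, $\mathcal J_\tau(\nu,w)$ is continuous in $\tau$, so $\mathcal J_\theta(\nu,w)\leq1$. Monotone convergence removes the bound on $w$. This proves \eqref{hold}.

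Suppose equality holds. By Lemma \ref{center}, after a transformation \eqref{act} and a rescaling, the pair is a normalized centered maximizer for $\tau=\theta$. Then \eqref{small} and Proposition \ref{key} give $z_\alpha=z_\beta=0$, so $\xi$ and $\nu$ are multiples of $\sigma$. Undoing \eqref{act} gives the stated pairs. Conversely, these pairs give equality because $\mathcal J_\theta$ is invariant.
\end{proof}

\section{$W_\delta(g)$ vs. $W_\gamma(g)$}\label{curv}

Let $\delta,\gamma$ be as in Theorem \ref{thmA}, and put
\[
\alpha=\frac n2-\gamma,\qquad\beta=\frac n2-\delta,\qquad\theta=\frac\beta\alpha .
\]
These satisfy the hypotheses of Theorem \ref{thmC}. By \eqref{dict}, inequality \eqref{AF} for $g=u^2\gs$ is the case $f=u^\alpha$ of
\begin{equation}\label{goal}
\big\||f|^\theta\big\|_\beta\leq\|f\|_\alpha^\theta .
\end{equation}

\subsection{Case $Q_{2\delta}\geq0$}

\begin{lemma}\label{dual}
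Let $1<\tau\leq\theta$, and let $f>0$ be smooth with $L_\beta(f^\tau)\geq0$. Put $\nu=L_\beta(f^\tau)\sigma$ and $w=f^{\tau-1}$. Then
\[
\|f^\tau\|_\beta^2\leq\mathcal J_\tau(\nu,w)\,\|f\|_\alpha^{2\tau}\leq\Lambda_\tau\|f\|_\alpha^{2\tau} .
\]
\end{lemma}

\begin{proof}
With $N=\|f^\tau\|_\beta^2$ and $q=\frac\tau{\tau-1}$, we have
\begin{equation}\label{NNN}
I_\beta(\nu)=\int w^qd\nu=\int f\,d(w\nu)=N .
\end{equation}
The Cauchy--Schwarz inequality gives $N^2\leq\|f\|_\alpha^2I_\alpha(w\nu)$. Raise this to the power $\tau$, and use $I_\alpha(w\nu)^\tau=\mathcal J_\tau(\nu,w)N^{2\tau-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA} when $Q^g_{2\delta}\geq0$]
By \eqref{dict}, Lemma \ref{dual} applies to $f=u^\alpha$ with $\tau=\theta$. Since $\Lambda_\theta=1$, we obtain \eqref{goal}. If equality holds, then $\mathcal J_\theta(\nu,w)=1$. Theorem \ref{thmC} gives $u^{\beta-\alpha}=w=c'\rho^{\beta-\alpha}$, so $g$ is round. For a round metric both sides of \eqref{AF} equal its radius.
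\end{proof}

\subsection{Case $0<\delta\leq1$}

If $\delta=1$, then $L_\beta=1-\frac4{n(n-2)}\Delta$. If $\delta<1$, then (see \cite{JLX})
\[
L_\beta h(x)=h(x)+\mathrm{p.v.}\!\int j(x,y)\big(h(x)-h(y)\big)d\sigma(y),\qquad j(x,y)=\frac{c}{|x-y|^{n+2\delta}},
\]
with $c=c(n,\delta)>0$. In both cases a maximum principle holds for $h\in C^{2\delta+\epsilon}(\Sn)$:
\begin{equation}\label{max}
h\leq0\ \text{ and }\ h(x_0)=0\quad\Longrightarrow\quad L_\beta h(x_0)\geq0 .
\end{equation}
Let $\mathcal C$ be the closed convex cone of those $A\in H^\gamma(\Sn)$ for which $L_\alpha A$ is a positive measure or zero. It is preserved by $e^{t\Delta}$. Every nonzero $A\in\mathcal C$ is bounded below by a positive constant, because $k_\alpha$ is.

\begin{lemma}\label{pos}
Let $0\neq f\in\mathcal C$ and $1<\tau\leq\theta$. If $f$ is smooth, then $L_\beta(f^\tau)\geq0$. In general $\|f^\tau\|_\beta^2\leq\Lambda_\tau\|f\|_\alpha^{2\tau}$.
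\end{lemma}

\begin{proof}
Let $f=K_\alpha\xi$ with $\xi\geq0$ smooth, and fix $x_0$. Jensen's inequality for the probability measure $f(x_0)^{-1}k_\alpha(x_0,\cdot)\,\xi\sigma$ gives
\[
f(x)^\theta\leq f(x_0)^{\theta-1}\int\frac{k_\alpha(x,y)^\theta}{k_\alpha(x_0,y)^{\theta-1}}\,\xi(y)\,d\sigma(y)=K_\beta\eta(x),
\]
with equality at $x=x_0$. Here $\eta(y)$ is a positive multiple of $(1-x_0\cdot y)^{\beta-\alpha}\xi(y)$. It is nonnegative and H\"older continuous, so $K_\beta\eta\in C^{2\delta+\epsilon}$ for some $\epsilon>0$. By \eqref{max}, $L_\beta(f^\theta)(x_0)\geq\eta(x_0)\geq0$.

By concavity there are $b_1,b_2\geq0$ such that $f^\tau\leq b_1f^\theta+b_2$, with equality at $x_0$. Applying \eqref{max} again gives $L_\beta(f^\tau)(x_0)\geq0$.

For general $f$, apply Lemma \ref{dual} to $e^{t\Delta}f$ and let $t\to0$. Since $H^\gamma\subset L^{n/\alpha}$ and $2\tau<n/\alpha$, the $\tau$-th powers converge in $L^2$. The norm $\|\cdot\|_\beta$ is lower semicontinuous under this convergence.
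\end{proof}

\begin{lemma}\label{compact}
Let $1<\tau<\theta$. If $f_i\to f$ weakly in $H^\gamma$, then $|f_i|^\tau\to|f|^\tau$ strongly in $H^\delta$.
\end{lemma}

\begin{proof}
By Rellich's theorem, $f_i\to f$ in $L^p$ for all $p<n/\alpha$. In particular $|f_i|^\tau\to|f|^\tau$ in $L^2$. Note that $(\tau-1)\alpha<\gamma-\delta$, and define $r>2$ by $\frac1r=\frac12-\frac{(\tau-1)\alpha}n$.

If $\delta=1$, then $\nabla f_i\to\nabla f$ in $L^{r'}$ for some $r'>r$. The claim follows from the chain rule and H\"older's inequality.

If $\delta<1$, choose $\delta<s<s'<1$ with $(\tau-1)\alpha<\gamma-s'$. Then $H^\gamma\subset W^{s',r}$. We have
\[
\big||f(x)|^\tau-|f(y)|^\tau\big|\leq\tau\big(|f(x)|+|f(y)|\big)^{\tau-1}|f(x)-f(y)| .
\]
With $\epsilon=2(s'-s)/(1-\frac2r)>0$, H\"older's inequality gives for the Gagliardo seminorms
\[
\big[|f|^\tau\big]^2_{H^s}\leq C[f]^2_{W^{s',r}}\left(\iint\frac{(|f(x)|+|f(y)|)^{n/\alpha}}{|x-y|^{n-\epsilon}}\,d\sigma\,d\sigma\right)^{1-\frac2r}\leq C\|f\|_\alpha^{2\tau} .
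\]
So $|f_i|^\tau$ is bounded in $H^s$, which embeds compactly in $H^\delta$.
\end{proof}

We now recall the decomposition of \cite{Mo}. Let $f\in H^\gamma$ be positive on a set of positive measure. Let $A$ be the point of $\mathcal C$ nearest to $f$ in the norm $\|\cdot\|_\alpha$, and put $B=A-f$. Then $\langle A,B\rangle_\alpha=0$, and $\langle A',B\rangle_\alpha\geq0$ for all $A'\in\mathcal C$. Taking $A'=K_\alpha\eta$ with smooth $\eta\geq0$ shows that $B\geq0$. Consequently $A\neq0$, and
\begin{equation}\label{moreau}
f=A-B,\qquad\|A+B\|_\alpha=\|f\|_\alpha .
\end{equation}
Put $\zeta=B/A\geq0$. For $1<\tau\leq\theta$ define
\[
R_\tau=\begin{cases}
\displaystyle\frac12\iint j(x,y)A(x)^\tau A(y)^\tau\chi_\tau\big(\zeta(x),\zeta(y)\big)\,d\sigma\,d\sigma,&\delta<1,\\[3mm]
\displaystyle\frac{4\tau^2}{n(n-2)}\int A^{2\tau}\big((1+\zeta)^{2\tau-2}-|1-\zeta|^{2\tau-2}\big)|\nabla\zeta|^2d\sigma,&\delta=1,
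\end{cases}
\]
where
\[
\chi_\tau(s,t)=\big((1+s)^\tau-(1+t)^\tau\big)^2-\big(|1-s|^\tau-|1-t|^\tau\big)^2 .
\]

\begin{proposition}\label{reflect}
For $1<\tau\leq\theta$ the integrand of $R_\tau$ is nonnegative, and $R_\tau=0$ implies $f\in\mathcal C$. For $1<\tau<\theta$,
\begin{equation}\label{refl}
\big\||f|^\tau\big\|_\beta^2+R_\tau\leq\big\|(A+B)^\tau\big\|_\beta^2 .
\end{equation}
\end{proposition}

\begin{proof}
For $s>0$ we have $|1-s|^{\tau-1}<(1+s)^{\tau-1}$. Integrating, we see that $\chi_\tau(s,t)>0$ for distinct $s,t\geq0$. So both integrands are nonnegative, and $R_\tau=0$ forces $\zeta$ to be constant. (If $\delta=1$, we use that $\zeta\in W^{1,1}$ and that $\nabla\zeta=0$ a.e. on $\{\zeta=0\}$.) Since $B=\zeta A$ is orthogonal to $A$, the constant is zero. Thus $f=A$.

To prove \eqref{refl}, first let $0\neq A\in\mathcal C$ and $B\geq0$ be any smooth functions, with $f=A-B$. For smooth $h>0$ and Lipschitz $v$, expanding the square gives
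\[
\|hv\|_\beta^2=\int v^2hL_\beta h\,d\sigma+\frac12\iint j(x,y)h(x)h(y)\big(v(x)-v(y)\big)^2d\sigma\,d\sigma
\]
if $\delta<1$. If $\delta=1$, the last term is replaced by $\frac4{n(n-2)}\int h^2|\nabla v|^2d\sigma$. Take $h=A^\tau$, so that $L_\beta h\geq0$ by Lemma \ref{pos}. Subtracting the identity for $v=|1-\zeta|^\tau$ from the one for $v=(1+\zeta)^\tau$ gives \eqref{refl}.

In general, apply this to $e^{t\Delta}A$ and $e^{t\Delta}B$. Let $t\to0$ along a sequence for which these converge a.e., together with their gradients if $\delta=1$. The two norms converge by Lemma \ref{compact}, and Fatou's lemma applies to $R_\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}, and of Theorem \ref{thmA} for $\delta\leq1$]
Stereographic projection, with the weight $\big(\frac2{1+|x|^2}\big)^\alpha$, identifies $H^\gamma(\Sn)$ with $\dot H^\gamma(\mathbb R^n)$. It turns \eqref{sob} into \eqref{goal}, and the stated extremals into the functions $c\rho^\alpha$. These give equality by \eqref{cov}. It remains to prove \eqref{goal} on $H^\gamma(\Sn)$ and to exclude other extremals.

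Let $1<\tau<\theta$. By Lemma \ref{compact}, $\||f|^\tau\|_\beta$ attains its maximum on the ball $\|f\|_\alpha\leq1$. After a change of sign, we may assume that the maximizer is positive on a set of positive measure. Then \eqref{moreau} and \eqref{refl} give $R_\tau=0$, so the maximizer lies in $\mathcal C$. By Lemma \ref{pos},
\begin{equation}\label{sub}
\big\||f|^\tau\big\|_\beta^2\leq\Lambda_\tau\|f\|_\alpha^{2\tau}\qquad\text{for all }f\in H^\gamma(\Sn).
\end{equation}
As $\tau\uparrow\theta$, we have $|f|^\tau\to|f|^\theta$ in $L^2$. So \eqref{goal} follows from \eqref{limit} and lower semicontinuity.

Now suppose that $\|f\|_\alpha=\||f|^\theta\|_\beta=1$, and choose the sign of $f$ as before. By Fatou's lemma, \eqref{refl}, and \eqref{sub} applied to $A+B$,
\[
1+R_\theta\leq\liminf_{\tau\uparrow\theta}\Big(\big\||f|^\tau\big\|_\beta^2+R_\tau\Big)\leq\lim_{\tau\uparrow\theta}\Lambda_\tau=1 .
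\]
Hence $f\in\mathcal C$. Put $f_i=e^{\Delta/i}f$, and let $(\nu_i,w_i)$ be the pair attached to $f_i$ in Lemma \ref{dual}, with $\tau=\theta$. Write $\xi_i=w_i\nu_i$ and $N_i=\|f_i^\theta\|_\beta^2$. Then $N_i\leq1$, and $N_i\to1$ by lower semicontinuity. By \eqref{NNN} and \eqref{hold} we have $I_\alpha(\xi_i)\leq1$, and therefore
\[
\|K_\alpha\xi_i-f_i\|_\alpha^2=I_\alpha(\xi_i)-2N_i+\|f_i\|_\alpha^2\leq2-2N_i\longrightarrow0 .
\]
So $\xi_i$ converges weakly to $\xi=L_\alpha f$, which has $I_\alpha(\xi)=1$. As in the proof of Lemma \ref{exist}, a weak limit $\nu$ of the $\nu_i$ satisfies $I_\beta(\nu)\leq1$, and $\xi=w\nu$ with $\int w^qd\nu\leq1$. Thus $(\nu,w)$ gives equality in \eqref{hold}. Theorem \ref{thmC} yields $\xi=c\rho^{n-\alpha}\sigma$, and then $f=c\rho^\alpha$ by \eqref{cov}.
\end{proof}

\subsection{Case $\delta>\frac52$}

In high orders the sign condition in Theorem \ref{thmA} cannot be omitted.

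\begin{proposition}\label{fail}
If $\theta$ is not an integer and $\delta\geq2\theta+\frac12$, then $W_\delta/W_\gamma$ is unbounded on $[\gs]$.
\end{proposition}

\begin{proof}
Let $g_\epsilon=u_\epsilon^2\gs$ with $u_\epsilon^\alpha=x_1^2+\epsilon$. As $\epsilon\to0$, $E_\gamma(g_\epsilon)$ stays bounded, while $u_\epsilon^\beta\to|x_1|^{2\theta}$ uniformly. In one variable, the Fourier transform of $|t|^{2\theta}$ is a nonzero multiple of $|s|^{-2\theta-1}$ away from $s=0$. Hence $|x_1|^{2\theta}\notin H^\delta(\Sn)$, and $E_\delta(g_\epsilon)\to\infty$.
\end{proof}

This applies whenever $\delta>\frac52$ and $\gamma$ is close to $\delta$. It also applies to the pair $Q_6$, $Q_8$ when $n\geq16$.

\section{Applications}\label{app}

We first let $\gamma$ tend to the critical order. Let $P_n$ be the operator on $\Sn$ with eigenvalues $l(l+1)\cdots(l+n-1)$. The Beckner--Onofri inequality \cite{Be} is the case $\delta=0$ of the next statement. Since $W_0\leq W_\delta$, each $\delta>0$ improves it.

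\begin{corollary}
Let $\delta$ and $g=e^{2\phi}\gs$ be as in Theorem \ref{thmA}. Then
\[
\log W_\delta(g)\leq\int\phi\,d\sigma+\frac1{2(n-1)!}\int\phi P_n\phi\,d\sigma ,
\]
and round metrics give equality.
\end{corollary}

\begin{proof}
By \eqref{FH} and \eqref{dict}, as $\alpha=\frac n2-\gamma\to0$,
\[
E_\gamma(g)=\|e^{\alpha\phi}\|_\alpha^2=1+2\alpha\int\phi\,d\sigma+\alpha\sum_{l\geq1}\frac{(n)_l}{(l-1)!}\|\phi_l\|^2+O(\alpha^2).
\]
So $\log W_\gamma(g)=\frac1{2\alpha}\log E_\gamma(g)$ tends to the right side, and we pass to the limit in \eqref{AF}.
\end{proof}

The pair $(\delta,\gamma)=(\frac12,1)$ can be stated without nonlocal operators. The result has exactly the form of the Alexandrov--Fenchel inequality between the total mean curvature and the total scalar curvature of a convex hypersurface in $\mathbb R^{n+1}$.

\begin{corollary}
Let $n\geq3$, and let $\bar g$ be a metric of nonnegative scalar curvature on the closed unit ball of $\mathbb R^{n+1}$ which is conformal to the Euclidean metric. Let $g$ be the induced metric on the boundary, and $H$ the average of its principal curvatures. Then
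\[
\frac1{|\Sn|}\int_{\Sn}H\,dv_g\leq\left(\frac1{n(n-1)|\Sn|}\int_{\Sn}R_g\,dv_g\right)^{\frac{n-1}{n-2}},
\]
with equality exactly when $\bar g$ is isometric to a Euclidean ball.
\end{corollary}

\begin{proof}
Write $\bar g=U^{\frac4{n-1}}|dx|^2$, so that $U$ is superharmonic. Let $U_0\leq U$ be the harmonic function with the same boundary values. The outward normal derivatives satisfy $\partial_rU\leq\partial_rU_0$. Since $1/e_l(\frac{n-1}2)=1+\frac{2l}{n-1}$, we get
\[
\frac1{|\Sn|}\int H\,dv_g=\int U\Big(U+\frac2{n-1}\partial_rU\Big)d\sigma\leq\|U\|^2_{\frac{n-1}2}=E_{1/2}(g)\leq E_1(g)^{\frac{n-1}{n-2}} .
\]
If equality holds, then $g$ is round, and $U=U_0$ by the Hopf lemma. So $\bar g$ is a multiple of the pullback of $|dx|^2$ by a M\"obius transformation of the ball. The converse is clear.
\end{proof}

Finally we return to general Poincar\'e-Einstein manifolds.

\begin{corollary}
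Let $(X^{n+1},g_+)$, $n\geq3$, be Poincar\'e-Einstein with conformal infinity $(M,[\hat g])$ of positive Yamabe type, and let $1<\gamma<\min\{2,\frac n2\}$. Then
\[
E_\gamma(h)\geq E_1(h)^{\frac{n-2\gamma}{n-2}}\qquad\text{for all }h\in[\hat g]
\]
holds exactly when $(X,g_+)$ is $\mathbb H^{n+1}$.
\end{corollary}

\begin{proof}
For $\mathbb H^{n+1}$ this is Theorem \ref{thmA}. Conversely, divide the inequality by $E_0(h)^{\frac{n-2\gamma}n}$ and take the infimum. Since $0<y_1\leq1$, we obtain $y_\gamma\geq y_1^{\frac{n-2\gamma}{n-2}}\geq y_1^\gamma$. So equality holds in Theorem \ref{thmZ}, and $(X,g_+)$ is $\mathbb H^{n+1}$.
\end{proof}

\end{document}
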